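\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bc}{{\bf c}}
\newcommand{\bd}{{\bf d}}
\newcommand{\cd}{\bc\bd}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\hz}{\hat{0}}
\newcommand{\ho}{\hat{1}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\setmin}{{\smallsetminus}}

\begin{document}
\title{Upper bound theorem for the $\cd$-index of Gorenstein* lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Billera and Ehrenborg, the cyclic polytope has the largest $\cd$-index among convex polytopes of given dimension and number of vertices. We prove this without convexity. The bound holds for every Gorenstein* lattice, in particular for every regular $CW$-sphere with the intersection property, and we determine when equality occurs. We also find the sharp upper bound for the $\cd$-index of centrally symmetric Gorenstein* lattices, and for the flag numbers of odd-dimensional manifolds with the intersection property. The proofs rest on a homological triangulation that uses no new vertices.
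\end{abstract}

\maketitle

\section{Introduction}

The upper bound theorem of McMullen \cite{McMullen} says that an $n$-dimensional polytope with $m$ vertices has at most as many faces of each dimension as the cyclic polytope $C(m,n)$. It has been extended in two directions. Stanley \cite{StanleyUBC} dropped convexity and proved it for simplicial spheres. Billera and Ehrenborg \cite{BilleraEhrenborg} kept convexity, but replaced the face numbers by the finer $\cd$-index. The purpose of this article is to prove a theorem that contains both extensions.

We first fix notation. Let $P$ be a graded poset of rank $n+1$, with least element $\hz$, greatest element $\ho$ and rank function $\rho$. For $S\subset\{1,\ldots,n\}$, the flag number $f_S$ counts the chains in $P$ whose set of ranks is $S$. We call $P$ Gorenstein* if the order complex of every open interval $(\tau,\sigma)$ has the real homology of a sphere of dimension $\rho(\sigma)-\rho(\tau)-2$. The flag numbers of such a poset are encoded in its $\cd$-index $\Psi_P$, a homogeneous polynomial of degree $n$ in noncommuting variables $\bc$ and $\bd$ of degrees $1$ and $2$ \cite{BayerKlapper}. The coefficients of $\Psi_P$ are nonnegative \cite{Karu}, and each $f_S$ is a nonnegative linear combination of them. Inequalities between $\cd$-polynomials are always meant coefficientwise.

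Murai and Nevo \cite{MuraiNevo} proposed nonlinear relations among the coefficients of $\Psi_P$. Inequalities of this kind were proved by Murai and Yanagawa \cite{MuraiYanagawa} and by Karu \cite{KaruM}. They bound the coefficient of a monomial with several $\bd$'s by coefficients of monomials with fewer $\bd$'s. For general Gorenstein* posets no bound in terms of the number of atoms is possible. For example, suspending a $(k+2)$-gon with two new vertices below it gives a poset with two atoms and $\cd$-index $\bc^3+k\bc\bd$.

The situation is different for lattices. Gorenstein* lattices include the face lattices of polytopes and of complete fans. They also include the face posets of regular $CW$-spheres in which any two closed cells meet in a closed cell or not at all. Ehrenborg and Karu \cite{EhrenborgKaru} proved Stanley's conjecture that the simplex has the smallest $\cd$-index in this class. Our main result is the matching upper bound.

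\begin{theorem}\label{thm-main}
Let $L$ be a Gorenstein* lattice of rank $n+1\geq 3$ with $m$ atoms. Then
\[ \Psi_L\leq \Psi_{C(m,n)}. \]
Equality holds if and only if $L$ is the face lattice of a simplicial homology sphere in which any $\lfloor n/2\rfloor$ vertices form a face.
\end{theorem}

In particular $f_S(L)\leq f_S(C(m,n))$ for all $S$. The coefficient of $\bd\bc^{n-2}$ in $\Psi_L$ is $m-2$, so for a lattice this one coefficient bounds all the others. For $n=4$ the theorem reads
\begin{multline*}
\Psi_L\leq \bc^4+(m-2)\,\bd\bc^2+\frac{m(m-3)}{2}\,\bc\bd\bc\\
+\frac{(m+1)(m-4)}{2}\,\bc^2\bd+(m-1)(m-4)\,\bd^2.
\end{multline*}
For any $n$, the right hand side can be computed by counting the lattice paths of \cite{KaruM}.

A lattice is \emph{centrally symmetric} if it has an automorphism of order two that fixes only $\hz$ and $\ho$. A centrally symmetric simplicial sphere is \emph{cs-$k$-neighborly} if any $k$ vertices, no two of them antipodal, form a face. Novik and Zheng \cite{NovikZheng} constructed, for all $r\geq n\geq 4$, a cs-$\lfloor n/2\rfloor$-neighborly $(n-1)$-sphere with $2r$ vertices. Denote it by $N(2r,n)$.

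\begin{theorem}\label{thm-cs}
Let $L$ be a centrally symmetric Gorenstein* lattice of rank $n+1\geq 5$ with $2r$ atoms. Then $r\geq n$ and
\[ \Psi_L\leq\Psi_{N(2r,n)}. \]
\end{theorem}

The method is local, so it also applies to manifolds. Cell complexes and homology manifolds are defined in Section~2.

\begin{theorem}\label{thm-mfd}
Let $Q$ be a cell complex with $m$ vertices that is a homology manifold of odd dimension $n-1$. Then $f_S(Q)\leq f_S(C(m,n))$ for all $S\subset\{1,\ldots,n\}$.
\end{theorem}

For simplicial complexes Theorem~\ref{thm-mfd} is due to Novik \cite{Novik}, and we reduce it to her result.

The plan of proof is that of McMullen and of Billera and Ehrenborg: pull the vertices to make the complex simplicial, and check that the invariant does not decrease. For polytopes, pulling is a geometric operation. For a lattice there are no coordinates, and the cells need not be topological balls. We use the combinatorial description of the pulling triangulation, classical for polytopes (see \cite{StanleyDec}), and show that it is a subdivision in the homological sense of \cite{EhrenborgKaru}. The lattice property enters through Lemma~\ref{lem-anti}, which is a form of a lemma in \cite[Section~2.4]{EhrenborgKaru}.

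These results fall short of the two main questions about Gorenstein* lattices. They do not decide whether the $\cd$-index of a lattice is the Hilbert function of a standard multigraded algebra, as in the conjecture of Murai and Nevo. Nor do they decide Stanley's conjecture \cite{StanleyH} that the toric $h$-vector of such a lattice is unimodal.

\section{Pulling triangulations}

All homology is reduced and has real coefficients. The homology of a poset is that of its order complex. Every simplicial complex contains the empty face, and $\{\emptyset\}$ is the sphere of dimension $-1$.

\begin{definition}
A \emph{cell complex} is a finite meet-semilattice $Q$ in which $[\hz,\sigma]$ is a Gorenstein* lattice for every $\sigma>\hz$. Its atoms are called vertices. It is a \emph{homology manifold of dimension $n-1$} if for every $\sigma>\hz$ the poset $Q_{>\sigma}$ has the homology of a sphere of dimension $n-\rho(\sigma)-1$.
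\end{definition}

If $L$ is a Gorenstein* lattice, then $L\setmin\{\ho\}$ is a cell complex. In any cell complex, a set of vertices that has an upper bound has a join. Fix a cell complex $Q$ and a total order $\prec$ on its vertices.

\begin{definition}\label{def-pull}
Let $\Delta$ consist of the empty set and of all sets of vertices $F=\{v_1\prec\cdots\prec v_k\}$ that have an upper bound in $Q$ and satisfy
\[ v_i \text{ is the first vertex below } v_i\vee v_{i+1}\vee\cdots\vee v_k, \qquad i=1,\ldots,k. \]
Define $\phi:\Delta\to Q$ by $\phi(F)=v_1\vee\cdots\vee v_k$ and $\phi(\emptyset)=\hz$.
\end{definition}

Removing elements from $F$ can only make the joins in the definition smaller, so the condition remains true for the elements that are left. Hence $\Delta$ is a simplicial complex. It has the same vertices as $Q$, and $\phi$ preserves the order. For an order ideal $I\subset Q$, write $\Delta_I=\phi^{-1}(I)$, which is a subcomplex of $\Delta$. We abbreviate
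\[ \Delta_\sigma=\Delta_{[\hz,\sigma]},\qquad \Delta_{\partial\sigma}=\Delta_{[\hz,\sigma)}. \]

\begin{lemma}\label{lem-cone}
Let $v$ be the first vertex below $\sigma>\hz$, and let
\[ A=\{\tau\leq\sigma \mid v\not\leq\tau\}. \]
Then $\Delta_\sigma$ is the cone over $\Delta_A$ with apex $v$.
\end{lemma}

\begin{proof}
Let $G\in\Delta_\sigma$ with $v\notin G$. If $v\leq\phi(G)$, then $v$ is the first vertex below $\phi(G)$. By Definition~\ref{def-pull} that vertex belongs to $G$, a contradiction. Thus $G\in\Delta_A$.

Conversely, let $G\in\Delta_A$. Then $v$ precedes all elements of $G$, and it is the first vertex below $v\vee\phi(G)\leq\sigma$. Hence $G\cup\{v\}\in\Delta_\sigma$.
\end{proof}

\begin{lemma}\label{lem-anti}
With the same notation, let $\tau\in A$. If $\tau\vee v=\sigma$, then $A_{>\tau}$ has the homology of a sphere of dimension $\rho(\sigma)-\rho(\tau)-2$. Otherwise $A_{>\tau}$ is acyclic.
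\end{lemma}

\begin{proof}
Put $u=\tau\vee v$, so that $\tau<u\leq\sigma$. An element above $\tau$ lies above $v$ if and only if it lies above $u$. Therefore
\[ A_{>\tau}=(\tau,\sigma)\setmin[u,\sigma). \]
If $u=\sigma$, this is the whole open interval $(\tau,\sigma)$. If $u<\sigma$, then $[u,\sigma)$ has a least element and is acyclic. The order complex of $(\tau,\sigma)$ is a homology sphere, so $A_{>\tau}$ is acyclic by Alexander duality.
\end{proof}

To pass from intervals in $Q$ to links in $\Delta$ we need the following standard gluing argument.

\begin{lemma}\label{lem-glue}
Let $J$ be a finite poset with least element $\sigma$. Let $X$ be a simplicial complex with subcomplexes $X_\tau$, $\tau\in J$. Assume that:
\begin{enumerate}
\item For each face $G\in X$ there is $\tau(G)\in J$ such that $G\in X_\tau$ if and only if $\tau\geq\tau(G)$.
\item $X_\sigma$ has the homology of a sphere of dimension $a\geq-1$, and $X_\tau$ is acyclic for $\tau>\sigma$.
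\end{enumerate}
Then $\rH_j(X)\cong\rH_{j-a-1}(J_{>\sigma})$ for all $j$.
\end{lemma}

\begin{proof}
Consider the double complex
\[ D_{p,q}=\bigoplus_{\tau_0<\cdots<\tau_p}\widetilde{C}_q(X_{\tau_0}),\qquad p\geq0,\ q\geq-1, \]
where $\widetilde{C}$ denotes the augmented chain complex. The horizontal differential is the alternating sum of the maps that omit one $\tau_i$.

For fixed $q$, the row is the direct sum, over the $q$-dimensional faces $G$, of the unaugmented chain complexes of the posets $J_{\geq\tau(G)}$. These posets have a least element, so the row has homology only at $p=0$, equal to $\widetilde{C}_q(X)$. Thus the total complex computes $\rH(X)$.

Now take homology in the vertical direction first. By (2), only the summands with $\tau_0=\sigma$ and $q=a$ survive, and each is one-dimensional. They form the augmented chain complex of $J_{>\sigma}$, with $p$ corresponding to dimension $p-1$. Hence the total homology in degree $p+a$ is $\rH_{p-1}(J_{>\sigma})$.
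\end{proof}

\begin{proposition}\label{prop-links}
Let $F\in\Delta$.
\begin{enumerate}
\item Let $\sigma\geq\phi(F)$. If $\sigma=\phi(F)$, then $\lk_{\Delta_\sigma}F$ has the homology of a sphere of dimension $\rho(\sigma)-|F|-1$. If $\sigma>\phi(F)$, then $\lk_{\Delta_\sigma}F$ is acyclic.
\item Let $I$ be an order ideal that contains $\tau=\phi(F)$. Then for all $j$
\[ \rH_j(\lk_{\Delta_I}F)\cong\rH_{j-\rho(\tau)+|F|}(I_{>\tau}). \]
\end{enumerate}
\end{proposition}

\begin{proof}
First note that (2) holds for an ideal $I$ as soon as (1) is known for all $\sigma\in I$. Indeed, apply Lemma~\ref{lem-glue} with
\[ J=I_{\geq\tau},\qquad X=\lk_{\Delta_I}F,\qquad X_\sigma=\lk_{\Delta_\sigma}F, \]
where the element attached to a face $G$ is $\phi(F\cup G)$, and $a=\rho(\tau)-|F|-1$.

We prove (1) by induction on $\rho(\sigma)$. It is clear for $\sigma=\hz$, where $\Delta_\sigma=\{\emptyset\}$. Let $\sigma>\hz$, and take $v$ and $A$ as in Lemma~\ref{lem-cone}. All elements of $A$ are smaller than $\sigma$, so we may use (2) for the ideal $A$.

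If $v\notin F$, then $\phi(F)\in A$, hence $\phi(F)<\sigma$. The link of $F$ in $\Delta_\sigma$ is a cone with apex $v$, so it is acyclic.

If $v\in F$, write $F=G\cup\{v\}$ with $G\in\Delta_A$, and put $\tau=\phi(G)$. Then $\phi(F)=\tau\vee v$, and
\[ \rH_j(\lk_{\Delta_\sigma}F)=\rH_j(\lk_{\Delta_A}G)\cong\rH_{j-\rho(\tau)+|G|}(A_{>\tau}). \]
By Lemma~\ref{lem-anti}, this vanishes for all $j$ when $\phi(F)<\sigma$. When $\phi(F)=\sigma$, it is one-dimensional for
\[ j=\rho(\sigma)-|G|-2=\rho(\sigma)-|F|-1 \]
and zero for other $j$.
\end{proof}

A maximal face of $\Delta_\sigma$ has link $\{\emptyset\}$, which is not acyclic. Part (1) therefore implies:
\begin{equation}\label{eq-pure}
\text{every maximal face $F$ of $\Delta_\sigma$ has $\phi(F)=\sigma$ and $|F|=\rho(\sigma)$.}
\end{equation}
In particular, $\phi$ is surjective.

\begin{theorem}\label{thm-triang}
Let $Q$ be a cell complex, with $\Delta$ as above.
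\begin{enumerate}
\item For every $\sigma>\hz$, the complex $\Delta_\sigma$ is a homology ball of dimension $\rho(\sigma)-1$ with boundary $\Delta_{\partial\sigma}$.
\item If $Q=L\setmin\{\ho\}$ for a Gorenstein* lattice $L$ of rank $n+1$, then $\Delta$ is a homology sphere of dimension $n-1$.
\item If $Q$ is a homology manifold of dimension $n-1$, then so is $\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F\in\Delta$ and $\tau=\phi(F)$. In case (2), the poset $Q_{>\tau}$ has the homology of a sphere of dimension $n-\rho(\tau)-1$. By Proposition~\ref{prop-links}(2), the link of $F$ has the homology of a sphere of dimension $n-|F|-1$. This proves (2). The same argument for nonempty $F$ proves (3).

Applying the argument to the ideal $[\hz,\sigma)$ shows that $\Delta_{\partial\sigma}$ is a homology sphere of dimension $\rho(\sigma)-2$. By Proposition~\ref{prop-links}(1), faces of $\Delta_{\partial\sigma}$ have acyclic links in $\Delta_\sigma$, and the links of the other faces have the homology of spheres of the right dimension. This is the statement (1).
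\end{proof}

\section{Gorenstein* lattices}

We use two known results about the $\cd$-index. For a simplicial homology sphere $\Delta$, we write $\Psi_\Delta$ for the $\cd$-index of its face lattice.

\begin{theorem}[{\cite[Theorem~1.5]{EhrenborgKaru}}]\label{thm-EK}
Let $\widehat{P}$ and $P$ be Gorenstein* posets of the same rank, and let
\[ \phi:\widehat{P}\setmin\{\ho\}\to P\setmin\{\ho\} \]
be surjective and order preserving. Assume that for every $\sigma$ the order complex of $\phi^{-1}[\hz,\sigma]\setmin\{\hz\}$ is a homology ball of dimension $\rho(\sigma)-1$, with boundary the order complex of $\phi^{-1}[\hz,\sigma)\setmin\{\hz\}$. Then $\Psi_P\leq\Psi_{\widehat{P}}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~3.1]{StanleyFlag}}]\label{thm-St}
There are $\cd$-polynomials $\Phi_0^n,\ldots,\Phi_{n-1}^n$ with nonnegative coefficients, such that every simplicial homology $(n-1)$-sphere $\Delta$ with $h$-vector $(h_0,\ldots,h_n)$ satisfies
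\[ \Psi_\Delta=\sum_{i=0}^{n-1}h_i\,\Phi_i^n. \]
\end{theorem}

Theorems~\ref{thm-main} and~\ref{thm-cs} are both special cases of the next bound. For a simplicial complex $\Gamma$ with face ring $\RR[\Gamma]$, define numbers $b_i(\Gamma)$ by
\[ \sum_i b_i(\Gamma)\,t^i=(1-t)^n\sum_i \dim\RR[\Gamma]_i\;t^i. \]
Note that $b_i(\Gamma)$ depends only on $n$ and on the faces of $\Gamma$ with at most $i$ vertices. If $\Gamma$ has dimension $n-1$, then $b_i(\Gamma)=h_i(\Gamma)$.

\begin{theorem}\label{thm-host}
Let $L$ be a Gorenstein* lattice of rank $n+1$. Let $\Gamma$ be a simplicial complex on the atoms of $L$ that is Cohen--Macaulay over $\RR$. Assume that for every $\sigma<\ho$ the atoms below $\sigma$ form a face of $\Gamma$. Then $\dim\Gamma\geq n-1$ and
\[ \Psi_L\leq\sum_{i=0}^{n-1}b_{\min(i,n-i)}(\Gamma)\,\Phi_i^n. \]
\end{theorem}

\begin{proof}
Let $\Delta$ be the complex of Definition~\ref{def-pull} for $Q=L\setmin\{\ho\}$. The order complex of the face poset of a simplicial complex is its barycentric subdivision. So by Theorem~\ref{thm-triang} and \eqref{eq-pure}, the map $\phi$ satisfies the hypotheses of Theorem~\ref{thm-EK}. Together with Theorem~\ref{thm-St} this gives
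\begin{equation}\label{eq-chain}
\Psi_L\leq\Psi_\Delta=\sum_{i=0}^{n-1}h_i(\Delta)\,\Phi_i^n.
\end{equation}

It remains to bound $h_i(\Delta)$, which we do as in \cite{StanleyUBC}. Every face of $\Delta$ has an upper bound smaller than $\ho$, so $\Delta\subset\Gamma$. Hence $\dim\Gamma\geq n-1$, and $\RR[\Delta]$ is a quotient of $\RR[\Gamma]$. Both rings are Cohen--Macaulay of Krull dimension at least $n$, so $n$ general linear forms $\theta_1,\ldots,\theta_n$ are a regular sequence on both. The surjection
\[ \RR[\Gamma]/(\theta_1,\ldots,\theta_n)\longrightarrow\RR[\Delta]/(\theta_1,\ldots,\theta_n) \]
shows that $h_i(\Delta)\leq b_i(\Gamma)$. Finally, $h_i(\Delta)=h_{n-i}(\Delta)$ by the Dehn--Sommerville equations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take for $\Gamma$ the full simplex on the $m$ atoms. The boundary of $C(m,n)$ has the same faces with at most $\lfloor n/2\rfloor$ vertices as $\Gamma$. Its $h$-numbers are therefore $b_{\min(i,n-i)}(\Gamma)$, and by Theorem~\ref{thm-St} the bound in Theorem~\ref{thm-host} equals $\Psi_{C(m,n)}$. The same computation shows that equality holds for every simplicial homology sphere in which any $\lfloor n/2\rfloor$ vertices form a face.

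Conversely, suppose that $\Psi_L=\Psi_{C(m,n)}$. Then equality holds in \eqref{eq-chain}, so $\Delta$ and $L\setmin\{\ho\}$ have the same number of elements. The surjection $\phi$ is thus a bijection. Let $F_\sigma$ be the face that maps to $\sigma$. By \eqref{eq-pure}, $F_\sigma$ is the only maximal face of $\Delta_\sigma$. Hence $\tau\leq\sigma$ if and only if $F_\tau\subset F_\sigma$, and $L$ is the face lattice of $\Delta$. Since $\Delta$ has the same face numbers as $C(m,n)$, any $\lfloor n/2\rfloor$ of its vertices form a face.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cs}]
Let $\alpha$ be the involution. For an atom $v$, the element $v\vee\alpha(v)$ is fixed by $\alpha$, so it equals $\ho$. Thus no $\sigma<\ho$ lies above both $v$ and $\alpha(v)$. We may therefore apply Theorem~\ref{thm-host} with $\Gamma$ the boundary of the cross-polytope on the $r$ pairs $\{v,\alpha(v)\}$. This gives $r\geq n$.

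The sphere $N(2r,n)$ has the same faces with at most $\lfloor n/2\rfloor$ vertices as $\Gamma$. As in the previous proof, the bound in Theorem~\ref{thm-host} equals $\Psi_{N(2r,n)}$.
\end{proof}

\begin{remark}
A poset that is Gorenstein* over some field is Gorenstein* over $\RR$. Indeed, the real Betti numbers of each interval are at most those over the given field, and the Euler characteristics agree. The theorems therefore hold for Gorenstein* lattices over any field.
\end{remark}

\section{Manifolds}

For a general manifold we compare flag numbers directly.

\begin{lemma}\label{lem-flags}
For any cell complex $Q$ and any set of ranks $S$, we have $f_S(Q)\leq f_S(\Delta)$.
\end{lemma}

\begin{proof}
Let $\sigma_1<\cdots<\sigma_k$ be a chain of type $S$. Choose a maximal face $F_1$ of $\Delta_{\sigma_1}$, extend it to a maximal face $F_2$ of $\Delta_{\sigma_2}$, and continue in this way. By \eqref{eq-pure}, $|F_i|=\rho(\sigma_i)$ and $\phi(F_i)=\sigma_i$. So $F_1\subset\cdots\subset F_k$ is a chain of type $S$ in $\Delta$, and it determines the original chain.
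\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mfd}]
By Theorem~\ref{thm-triang}(3), $\Delta$ is a simplicial homology manifold of odd dimension $n-1$ with $m$ vertices. Novik's upper bound theorem \cite{Novik} states that such a complex has at most as many faces of each dimension as $C(m,n)$.

In a simplicial complex, $f_S$ for nonempty $S$ is the number of faces with $\max S$ vertices, multiplied by a positive constant that depends only on $S$. Hence $f_S(\Delta)\leq f_S(C(m,n))$, and Lemma~\ref{lem-flags} completes the proof.
\end{proof}

\end{document}
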